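\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{pp}[df]{Proposition}
\newtheorem{lm}[df]{Lemma}
\newtheorem{co}[df]{Corollary}
\newtheorem{Mthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\fk}{\mathfrak}
\newcommand{\wht}{\widehat}
\newcommand{\ovl}{\overline}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\im}{\mathbf i}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\wht\Omega}
\newcommand{\om}{\wht\omega}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\supp}{\mathrm{supp}\,}

\title{Collapsing Conformal Nets and Non-negative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

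\begin{document}
\sloppy
\setcounter{section}{-1}
\maketitle

\begin{abstract}
Kontsevich and Soibelman conjectured that when the spectral gap of a sequence of unitary two-dimensional conformal field theories tends to zero, the light states turn into functions on a space of non-negative Ricci curvature. We prove this, with curvature understood in the sense of Bakry and \'Emery, for arbitrary local M\"obius covariant nets on two-dimensional Minkowski space. The light operators converge to a commutative algebra, the rescaled conformal Hamiltonian generates a diffusion satisfying $\mathrm{CD}(0,\infty)$, and the metric is the limit of timelike commutators. We deduce that one light state always comes with a tower of them: there is an absolute constant $C$ such that the scaling dimensions satisfy $d_k\leq Ck^2d_1$ whenever $d_1$ is small in terms of $k$. The exponent $2$ is optimal.
\end{abstract}

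\tableofcontents

\section{Introduction}

A full conformal field theory is a local extension of a tensor product of two chiral conformal nets. Extensions of finite index are classified by Q-systems \cite{LR95,Reh00}; a Connes fusion treatment of this correspondence for chiral nets is given in \cite{Gui21}. This method describes the theories lying over one given net. It says little about the space of all theories, and in particular about sequences along which the chiral nets change and their representation categories grow without bound.

Kontsevich and Soibelman \cite[Sec. 2]{KS01} proposed a picture of such degenerations, modeled on the collapse of Riemannian manifolds. Suppose that the gap $\eps$ above the vacuum tends to $0$. Then the states with scaling dimension $O(\eps)$ should form a commutative algebra of functions on a space $X$, the conformal Hamiltonian divided by $\eps$ should become a Laplacian, and $X$ should have non-negative Ricci curvature. Soibelman \cite{Soi11}, following ideas of Kontsevich, formulated the last property through the Bakry--\'Emery inequality. Roggenkamp and Wendland \cite{RW04} constructed the commutative algebra for sequences whose structure constants converge, and computed it for tori and minimal models. In connection with the CFT distance conjecture \cite{PRVV21}, Ooguri and Wang \cite{OW24} argued that a light operator generates an infinite tower, assuming that four-point functions have limits. To our knowledge, the curvature statement has not been proved for general theories.

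We prove it for nets of von Neumann algebras. The space $X$ is constructed in Prop. \ref{limit}. Main Thm. \ref{main1} says that the limit of the Hamiltonians generates a diffusion on $X$ satisfying the Bakry--\'Emery condition $\mathrm{CD}(0,\infty)$. The hypotheses are only the axioms of a local M\"obius covariant net. Specifically:
\begin{itemize}
\item No rationality, modular invariance or finite index condition is imposed.
\item The nets need not have a stress tensor, nor a discrete spectrum.
\item Correlation functions are not assumed to converge, or even to stay bounded.
\item The nets need not belong to a continuous family.
\end{itemize}

Our second result involves no limit. Let $d_1\leq d_2\leq\cdots$ be the scaling dimensions of the non-vacuum states. Main Thm. \ref{main2} says that $d_k\leq Ck^2d_1$, with $C$ an absolute constant, as soon as $d_1$ is smaller than a number depending only on $k$. Through the Longo--Rehren Q-system, this also constrains the conformal weights of every completely rational chiral net (Cor. \ref{chiral}).

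The curvature bound comes from the joint spectral measure of the two lightlike translations. On a logarithmic scale, its distribution function depends only on the sum of the two variables, and a function of this form is a distribution function only if it is convex. This use of positivity is in the spirit of the $c$-theorem \cite{Zam86}. The diffusion property comes from the Leibniz rule for timelike commutators. Our other tools are an identity of Buchholz, D'Antoni and Longo \cite{BDL07} and a scaling limit in the style of Fredenhagen and J\"or\ss{} \cite{FJ96}. Main Thm. \ref{main2} is the analog of Liu's bound on eigenvalue ratios of manifolds \cite{Liu14}. Its proof uses Ledoux's argument for Buser's inequality \cite{Led94} and a dyadic decomposition as in \cite{BL06}.

The proposal in \cite{KS01} has further parts which we do not prove. We do not show that $X$ is compact or is a manifold away from a singular set, and we do not bound its dimension by the central charge. Our $X$ is a measure space with a diffusion. Also, the smallness threshold in Main Thm. \ref{main2} is not effective.

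\section{Backgrounds}

Inner products $\bk{\cdot|\cdot}$ are linear in the first variable.

\subsection*{Nets on Minkowski space}

We use light-cone coordinates $z=(z^+,z^-)$ on $\Rbb^2$. A \textbf{double cone} is a product of two bounded open intervals. Points $z,w$ are \textbf{spacelike} if $(z^+-w^+)(z^--w^-)<0$, and $z$ is in the \textbf{future} of $w$ if both differences are positive. Let $G$ be the product of two copies of the universal cover of $\mathrm{PSL}(2,\Rbb)$. It acts locally on $\Rbb^2$ by fractional linear maps.

\begin{df}
A \textbf{net} $\mc A$ assigns to each double cone a von Neumann algebra on a Hilbert space $\mc H$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item (Isotony and locality) The assignment is increasing, and the algebras of spacelike double cones commute.
\item (Covariance) There is a strongly continuous unitary representation $U$ of $G$ with $\Ad U(g)\mc A(O_1)=\mc A(gO_1)$ whenever $g$ is joined to $1$ by a path along which the image of $\ovl{O_1}$ stays in $\Rbb^2$.
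\item (Positivity of energy) The generators $P_\pm$ of the translations are positive.
\item (Vacuum) The $G$-invariant vectors are the multiples of a unit vector $\Omega$, which is cyclic for $\mc A$.
\end{enumerate}
\end{df}

We write $\omega$ for the vacuum state and $\tau_z=\Ad e^{\im(z^+P_++z^-P_-)}$. The unitary $D_{s,s'}$ implements $z\mapsto(e^{-s}z^+,e^{-s'}z^-)$, and $\alpha_{s,s'}=\Ad D_{s,s'}$, $\alpha_s=\alpha_{s,s}$. The positive operators $L_0,\ovl L_0$ generate the rotations in the angles $2\arctan z^\pm$. The \textbf{conformal Hamiltonian} is $H=L_0+\ovl L_0$.

Let $O=(-1,1)^2$ and $M=\mc A(O)$. The vector $\Omega$ is cyclic and separating for $M$. Its modular group is $\Delta^{\im t}=U(\delta_t,\delta_t)$, where $\delta_t$ is the M\"obius flow fixing $\pm1$. Moreover $e^{2\pi\im(L_0-\ovl L_0)}=1$. See \cite{BGL93}, \cite[Sec. 2]{KL04} and \cite{MT19}.

For $x\in M$ set $\iota(x)=\Delta^{1/4}x\Omega$. Then $\|\iota(x)\|\leq\|x\Omega\|$ if $x=x^*$. By the self-duality of the natural cone,
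\begin{align}
0\leq\bk{\iota(x)|\iota(y)}\leq\omega(x)\qquad(0\leq x,y\leq1).\label{cone}
\end{align}
In a positive energy representation of the M\"obius group, conjugation by $\Delta^{1/4}$ turns the dilations fixing the midpoint of the interval into the semigroup $e^{-sL_0}$ \cite{BDL07}. Applying this to both factors of $G$ gives
\begin{align}
\iota(\alpha_s(x))=e^{-sH}\iota(x)\qquad(x\in M,\ s\geq0).\label{bdl}
\end{align}
Let $K=\log\Delta$ and $R(x)=\pi^{-1/2}\int e^{-t^2}\Delta^{\im t}x\Delta^{-\im t}dt$. The map $R:M\to M$ is unital and positive, preserves $\omega$, and satisfies
\begin{align}
R(x)\Omega=k(K)\iota(x),\qquad k(\lambda)=e^{-(\lambda^2+\lambda)/4}.\label{smooth}
\end{align}

\begin{lm}\label{timelike}
If $\ovl{O_2}$ lies in the future of $\ovl{O_1}$, then $e^{-2\pi\im\ovl L_0}\mc A(O_2)e^{2\pi\im\ovl L_0}$ commutes with $\mc A(O_1)$.
\end{lm}

\begin{proof}
Let $(a,b)$ and $(c,d)$ be the ranges of the angle $2\arctan z^-$ on $O_1$ and $O_2$, so that $-\pi<a<b<c<d<\pi$. Choose $s\in(\pi-c,\pi-b)$. Rotate $O_1$ by $s$ and $O_2$ by $s-2\pi$ in this angle. Both motions stay in $\Rbb^2$, and the resulting double cones are spacelike.
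\end{proof}

\subsection*{Vectors of small scaling dimension}

Let $\fk L$ be the spectral subspace of $H$ for $[0,1/2)$. On $\fk L$ we have $L_0=\ovl L_0=:h<1/4$, and $\fk L$ consists of lowest weight vectors. So the representation generated by $\fk L$ is the direct integral, over the spectral decomposition of $h$ on $\fk L$, of the spaces $L^2([0,\infty)^2,\nu_h\otimes\nu_h)$. Here
\begin{align*}
d\nu_h=p^{2h-1}dp/\Gamma(2h),
\end{align*}
and $\nu_0$ is the point mass at $0$. For $\psi\in\fk L$ and a function $F(p_+,p_-)$, possibly depending on $h$, we write $F\cdot\psi$ for the corresponding vector.

In this standard model $\psi=4^he^{-p_+-p_-}\cdot\psi$, the operators $P_\pm$ multiply by $p_\pm$, and $e^{2\pi\im\ovl L_0}$ multiplies by $e^{2\pi\im h}$. In each variable, a M\"obius map $g$ sends $e^{\im p\zeta}$ (with $\mathrm{Im}\,\zeta>0$) to $g'(\zeta)^he^{\im pg(\zeta)}$. In particular
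\begin{align}
D_{s,s'}(F\cdot\psi)=e^{-(s+s')h}F(e^{-s}p_+,e^{-s'}p_-)\cdot\psi.\label{dil}
\end{align}
It follows that for $\psi,\psi'\in\fk L$,
\begin{align}
\bk{U(g)\psi|\psi'}=\bk{e^{-\ell(g)H}\psi|\psi'},\label{coef}
\end{align}
where $\ell$ is a continuous function on $G$, independent of the net, whose value at $D_{s,s'}$ is $\log(\cosh\frac s2\cosh\frac{s'}2)$.

For $\varphi\in C_c^\infty(\Rbb^2)$ let $\wht\varphi(p)=\int\varphi(z)e^{\im(p_+z^++p_-z^-)}dz$. The \textbf{marginals} of $\varphi$ are its integrals over $z^-$ and over $z^+$. If $\int\varphi=0$, set
\begin{align*}
N(\varphi)=\int_0^\infty\big(|\wht\varphi(p,0)|^2+|\wht\varphi(0,p)|^2\big)\frac{dp}p.
\end{align*}

\begin{lm}\label{model}
The following hold for $\psi\in\fk L$, with constants independent of the net.
\begin{enumerate}[label=(\alph*)]
\item $\|\wht\varphi\cdot\psi-(\int\varphi)\psi\|\leq C_\varphi\|H^{1/2}\psi\|$.
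\item If $\int\varphi=0$, then $\|\wht\varphi\cdot\psi\|^2\leq CN(\varphi)\|H^{1/2}\psi\|^2+C_\varphi\|H\psi\|^2$.
\item $k(K)\psi=\kappa_h\cdot\psi$, where $|\kappa_h(p)-\kappa_h(0)|\leq C(p_++p_-)$ and $\kappa_h(0)=1+O(h)$.
\end{enumerate}
\end{lm}

\begin{proof}
If $|F(p)|\leq C\min(p,1/p)$, then $\int|F|^2d\nu_h=2h\int|F|^2dp/p+O(h^2)$. When $\int\varphi=0$, write
\begin{align*}
\wht\varphi=\wht\varphi(p_+,0)e^{-p_-}+e^{-p_+}\wht\varphi(0,p_-)+r.
\end{align*}
Then $r$ vanishes on both axes, so its square norm is $O(h^2)$. This proves (b). The same argument, applied to $\wht\varphi-(\int\varphi)e^{-p_+-p_-}$, proves (a).

For (c), write $k(K)=\int\gamma(t)\Delta^{\im t}dt$, where $\gamma$ is a shifted Gaussian of integral $1$. Then
\begin{align*}
\kappa_h(p)=4^h\int\gamma(t)\,\delta_t'(\im)^{2h}e^{\im(p_++p_-)\delta_t(\im)}dt.
\end{align*}
Since $\delta_t(\im)$ lies on the upper unit semicircle and $\log\delta_t'(\im)=O(|t|)$, the claim follows.
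\end{proof}

\subsection*{Dirichlet forms}

We refer to \cite[Ch. I]{BH91} for the following facts. Functions are real here. Let $P_t=e^{-tL}$ be a self-adjoint \textbf{sub-Markovian} semigroup on $L^2(X,m)$, which means that $0\leq f\leq 1$ implies $0\leq P_tf\leq1$. (Any such $X$ is a union of $\sigma$-finite invariant parts, so the $\sigma$-finite theory applies.) Let $\mc E$ be the quadratic form of $L$. The bounded functions in its domain form an algebra. For such functions set
\begin{align}
\Gamma[f,g;w]=\tfrac12\big(\mc E(f,gw)+\mc E(g,fw)-\mc E(w,fg)\big).\label{carre}
\end{align}
We say $\mc E$ has a \textbf{carr\'e du champ} if $\Gamma[f,g;w]=\int w\,\Gamma(f,g)\,dm$ for some $\Gamma(f,g)\in L^1$. We write $\Gamma(f)=\Gamma(f,f)$. The form is \textbf{strongly local} if
\begin{align}
\mc E\big(F_1(f)-F_1(0),F_2(f)-F_2(0)\big)=0\label{local}
\end{align}
for all $F_1,F_2\in C_c^\infty(\Rbb)$ with disjoint supports. Each of these two properties needs to be checked only for $f$ in a form-dense subspace.

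When both hold, $P_t$ is a \textbf{diffusion}. Then $\Gamma$ extends to the whole form domain, $\mc E(f,g)=\int\Gamma(f,g)dm$, and $\Gamma(F(f),g)=F'(f)\Gamma(f,g)$ for Lipschitz $F$ with $F(0)=0$. The condition $\mathrm{CD}(0,\infty)$ of Bakry and \'Emery \cite{BE85} is the inequality $\Gamma(P_tf)\leq P_t\Gamma(f)$. On a complete Riemannian manifold with measure $e^{-V}d\mathrm{vol}$ one has $\Gamma(f)=|\nabla f|^2$, and the condition is equivalent to $\mathrm{Ric}+\nabla^2V\geq0$.

\section{The limit space}

From now on we fix nets $\mc A_n$, numbers $\eps_n>0$ tending to $0$, numbers $\rho_n\in(0,1]$, and a free ultrafilter. We drop the index $n$. Limits and the symbols $O(\cdot),o(\cdot)$ refer to the ultrafilter, and a bounded sequence of vectors is regarded as an element of the ultraproduct Hilbert space. Set
\begin{align*}
\Om=\rho^{-1/2}\Omega,\qquad\om=\rho^{-1}\omega,\qquad\wht\iota=\rho^{-1/2}\iota.
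\end{align*}
The setting of \cite{KS01} is $\rho=1$. Allowing $\rho\to0$ lets us magnify regions of $X$ whose probability in the vacuum is small. This will be needed in Sec. \ref{towersec}.

Let $\mc K$ be the closure, in the ultraproduct, of the bounded sequences lying in the spectral subspace of $H$ for $[0,\lambda\eps]$ for some $\lambda$. The operators $e^{-tH/\eps}$ define a strongly continuous semigroup $P_t=e^{-tL}$ on $\mc K$. By \eqref{coef}, each $U(g)$ fixes $\mc K$ pointwise, uniformly for $g$ in compact sets. In particular, $F(K)$ acts on $\mc K$ as $F(0)$ for every bounded continuous $F$. Also by \eqref{coef},
\begin{align}
\lim\bk{D_{u/\eps,v/\eps}\xi|\xi'}=\bk{P_{(u+v)/2}\xi|\xi'}\qquad(\xi,\xi'\in\mc K,\ u,v\geq0).\label{twopt}
\end{align}

\begin{df}
Let $x$ be a norm-bounded sequence of positive operators, all localized in one double cone. We call $x$ \textbf{light} if $\om(x)$ is bounded and $x\Om\in\mc K$. A \textbf{light operator} is a linear combination of such sequences. Its \textbf{class} is $[x]=x\Om\in\mc K$. We write $\|x\|=\lim\|x_n\|$.
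\end{df}

\begin{pp}\label{limit}
The light operators form a $*$-algebra. There is a measure space $(X,m)$ and a unitary from the closed span of the classes onto $L^2(X,m)$, under which $x\mapsto[x]$ is a $*$-homomorphism into $L^2\cap L^\infty$. The semigroup $P_t$ preserves $L^2(X,m)$ and is sub-Markovian. If $\rho=1$, then $m$ is a probability measure.
\end{pp}

\begin{proof}
Step 1. Translations and dilations act transitively on the double cones and fix $\mc K$. So a light operator has a copy, with the same class, in every double cone. Let $x,y$ be light. Choose copies $x',y'$ which are spacelike to each other and to $x,y$. In the ultraproduct,
\begin{align*}
xy\Om=y'x\Om=y'x'\Om=x'y'\Om=x'y\Om=yx\Om.
\end{align*}
This vector depends only on $[x]$ and $[y]$. Similarly $\lim\om(xy)=\lim\om(y'x)=\lim\om(yx)$.

Step 2. We show $xy\Om\in\mc K$. We may assume $x,y\in M$. For any homomorphism $\beta:M\to M$, a copy of $y$ commuting with $M$ gives
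\begin{align}
\lim\|(\beta(xy)-xy)\Om\|\leq\|x\|\lim\|(\beta(y)-y)\Om\|+\|y\|\lim\|(\beta(x)-x)\Om\|.\label{prod}
\end{align}
Let $z$ be the real or the imaginary part of $xy$. Taking for $\beta$ the modular automorphisms, we see that the spectral measure of $K$ in $z\Om$ concentrates at $0$. As $\|\Delta^{1/2}z\Om\|=\|z\Om\|$ is bounded, we get $\wht\iota(z)=z\Om$ in the ultraproduct. The same holds for every light operator in $M$.

Next take $\beta=\alpha_{t/\eps}$. By \eqref{twopt}, the right side of \eqref{prod} tends to $0$ with $t$. By \eqref{bdl}, so does $\lim\|(1-e^{-tH/\eps})\wht\iota(z)\|$. Hence $z\Om\in\mc K$. By polarization, $xy$ is a linear combination of operators $w^*w$ with $w$ light, and $\om(w^*w)$ is bounded. So $xy$ is light.

Step 3. If $x$ is light and positive and $\delta>0$, then $\|(x-x^2(\delta+x)^{-1})\Om\|^2\leq\delta\,\om(x)$. Approximating $t/(\delta+t)$ by polynomials, we see that the classes of products span a dense subspace. Thus the classes form a commutative Hilbert algebra, and its completion is a space $L^2(X,m)$.

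If $x$ is light and self-adjoint and $F\geq0$ is continuous and vanishes near $0$, then $F(x)$ is light with class $F([x])$. So each $f\in L^2$ with $0\leq f\leq 1$ is an $L^2$-limit of classes of light positive contractions $x\in M$. For such $x$, the operator $R\alpha_{t/\eps}(x)$ is a light positive contraction with class $P_t[x]$, by \eqref{bdl} and \eqref{smooth}. This proves the claims on $P_t$. If $\rho=1$, the identity is light and its class has norm $1$.
\end{proof}

\begin{Mthm}\label{main1}
For any nets $\mc A_n$ and any $\eps_n,\rho_n$ as above, the semigroup $P_t=\lim e^{-tH/\eps}$ on $L^2(X,m)$ is a diffusion, and it satisfies
\begin{align}
\Gamma(P_tf)\leq P_t\Gamma(f)\label{BE}
\end{align}
for all real $f$ in the form domain. For real $f\in L^2\cap L^\infty$ we also have
\begin{align}
2t\,\Gamma(P_tf)\leq\|f\|_\infty^2.\label{revP}
\end{align}
\end{Mthm}

The proof occupies the next three sections.

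\section{Bounded pointlike fields}

Let $x\in M$ be light and self-adjoint, and let $T_0,T>0$. Set
\begin{align*}
f=P_{T_0+T}[x],\qquad Y=\alpha_{T/\eps}R\,\alpha_{T_0/\eps}(x),\qquad f(\varphi)=\int\varphi(z)\tau_z(Y)dz.
\end{align*}
We write $f\in\mc D$ to mean that $f$ is given with such data. The functions so obtained contain a form-dense subspace of the real functions. The operator $Y$ is localized in $e^{-T/\eps}O$. So $f(\varphi)$ is localized arbitrarily close to $\supp\varphi$, and $\|f(\varphi)\|\leq\|x\|\|\varphi\|_1$.

For a function $\chi$ of one variable, let $\chi^u(s)=e^{u/\eps}\chi(e^{u/\eps}s)$. Define $\varphi^{u,v}$ likewise, using $u$ for the first variable and $v$ for the second.

\begin{lm}\label{point}
For $f\in\mc D$ there is a sequence $\psi\in\fk L$ representing $f$, with $\|H^je^{TH/\eps}\psi\|=O(\eps^j)$ for all $j\geq0$, such that for each $\varphi$ and each $T'<T$,
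\begin{align*}
f(\varphi^{u,v})\Om=\wht{\varphi^{u,v}}\cdot\psi+O(e^{-c/\eps})
\end{align*}
for some $c>0$, uniformly for $0\leq u,v\leq T'$. In particular $f(\varphi)$ is light, with class $(\int\varphi)f$.
\end{lm}

\begin{proof}
Let $\psi_0$ be the component of $e^{-T_0H/\eps}\wht\iota(x)$ in $\fk L$. The other component has norm $O(e^{-T_0/2\eps})$. Thus by \eqref{bdl}, \eqref{smooth}, \eqref{dil} and Lemma \ref{model}-(c), up to an error of this size,
\begin{align*}
f(\varphi^{u,v})\Om=\wht{\varphi^{u,v}}(p)\,\kappa_h(e^{-T/\eps}p)\cdot e^{-TH/\eps}\psi_0.
\end{align*}
Set $\psi=\kappa_h(0)e^{-TH/\eps}\psi_0$. Replacing $\kappa_h(e^{-T/\eps}p)$ by $\kappa_h(0)$ costs $O(e^{-(T-T')/\eps})$. Indeed, the $L^2(\nu_h\otimes\nu_h)$-norm of $(p_++p_-)\wht{\varphi^{u,v}}$ is at most $Ce^{T'/\eps}e^{(u+v)h/\eps}$, and the last factor is absorbed by $e^{-TH/\eps}$. The final claim follows from Lemma \ref{model}-(a), applied to the positive parts of $x$ and $\varphi$.
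\end{proof}

Let $\fk P_0$ be the algebra generated by all $f(\varphi)$, and let $\fk P=\mathbb C1+\fk P_0$.

\begin{lm}\label{small}
Let $f\in\mc D$ and $b\in\fk P$. If $\int\varphi=0$, then $\|f(\varphi)b\Om\|=O(\sqrt\eps)$. If both marginals of $\varphi$ vanish, then $\|f(\varphi)b\Om\|=o(\sqrt\eps)$.
\end{lm}

\begin{proof}
For $b=1$, Lemmas \ref{model}-(b) and \ref{point} give
\begin{align}
\|f(\varphi)\Om\|^2\leq C_fN(\varphi)\eps+O(\eps^2).\label{Nest}
\end{align}
The Fourier transforms of the mean-zero test functions supported in a given interval are dense in $L^2(\Rbb_+,dp/p)$. This is because a boundary value of a function holomorphic on the upper half-plane cannot vanish on an interval unless it is zero. So for any $\varphi_0$ there is $\varphi_1$, supported in a prescribed double cone and with the same integral, such that $N(\varphi_0-\varphi_1)$ is as small as we like.

By \eqref{Nest}, we may therefore replace the last factor of a product of fields, acting on $\Om$, by a field spacelike to everything else, at a cost of $\delta\sqrt\eps$. We commute this field to the left and repeat. Thus for each $\delta>0$ there is $b'\in\fk P$, commuting with $f(\varphi)$, such that $\|(b-b')\Om\|\leq\delta\sqrt\eps$. Then
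\begin{align*}
\|f(\varphi)b\Om\|\leq\|b'\|\,\|f(\varphi)\Om\|+\|f(\varphi)\|\,\delta\sqrt\eps.
\end{align*}
Both claims now follow from \eqref{Nest}, since $N(\varphi)=0$ when the marginals vanish.
\end{proof}

\section{Curvature from positivity of energy}

\begin{pp}\label{convex}
Let $f\in L^2\cap L^\infty$ be real, let $w\in L^2$ be non-negative, and let $S>0$. Then
\begin{align*}
\Phi(r)=\int w\,P_r\big((P_{S-r}f)^2\big)dm
\end{align*}
is a convex function on $[0,S]$.
\end{pp}

\begin{proof}
By approximation we may assume $f=[x]$ and $w=[y^*y]$, where $x\in M$ is light and self-adjoint, and $y$ is light and spacelike to a neighborhood of the origin. The function $\Phi$ is continuous, so it suffices to prove convexity on $(0,T)$ for each $T<S$. Put $T_0=S-T$. Let $Y$ and $g=P_Sf\in\mc D$ be defined by $x,T_0,T$, and set $\Xi=Yy\Om$.

Choose $\chi\in C_c^\infty(\Rbb)$ with $\chi\geq0$ and $\int\chi=1$, and let $\varphi=\chi\otimes\chi$. Let $0<u,v<T$. Since small translations fix $y\Om$ uniformly,
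\begin{align}
\wht\chi(e^{-u/\eps}P_+)\wht\chi(e^{-v/\eps}P_-)\Xi=\int\varphi^{u,v}(z)\tau_z(Y)\tau_z(y)\Om\,dz=g(\varphi^{u,v})y\Om+o(1).\label{cut}
\end{align}
By Lemma \ref{point} and \eqref{dil}, the operator $a=\alpha_{u/\eps,v/\eps}^{-1}(g(\varphi^{u,v}))$ is light, with class $P_{S-(u+v)/2}f$. As $y$ commutes with $g(\varphi^{u,v})$, the square norm of \eqref{cut} is, in the limit,
\begin{align*}
\lim\bk{D_{u/\eps,v/\eps}a^2\Om|y^*y\Om}\overset{\eqref{twopt}}{=}\Phi\Big(\frac{u+v}2\Big).
\end{align*}

Let $\mu$ be the limit of the joint spectral measures of $(\eps\log P_+,\eps\log P_-)$ in the vectors $\Xi$. It is a finite positive measure on $[-\infty,\infty]^2$. The function $|\wht\chi(e^{-u/\eps}p)|^2$ is at most $1$. For each $\delta>0$, it tends uniformly to $1$ on $\eps\log p\leq u-\delta$, and to $0$ on $\eps\log p\geq u+\delta$. Since $\Phi$ is continuous, we conclude that
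\begin{align*}
\mu\big([-\infty,u]\times[-\infty,v]\big)=\Phi\Big(\frac{u+v}2\Big).
\end{align*}
The square $(r-\delta,r+\delta]^2$ therefore has measure $\Phi(r+\delta)-2\Phi(r)+\Phi(r-\delta)$. This number is non-negative, so $\Phi$ is convex.
\end{proof}

\begin{rem}\label{BErem}
This convexity is the weak form of the Bakry--\'Emery condition, cf. \cite[Lem. 2.1, Cor. 2.3]{AGS15}. Suppose that $f$ and $w\geq0$ are bounded and in the form domain. Then $\Phi'(r)=2\Gamma[P_{S-r}f,P_{S-r}f;P_rw]$. So the inequalities $\Phi'(0)\leq\Phi'(S)$ and $S\Phi'(0)\leq\Phi(S)$ read
\begin{align*}
\Gamma[P_Sf,P_Sf;w]\leq\Gamma[f,f;P_Sw],\qquad 2S\,\Gamma[P_Sf,P_Sf;w]\leq\|f\|_\infty^2\|w\|_1.
\end{align*}
The second shows that $\Gamma[P_Sf,P_Sf;\cdot]$ has a bounded density. Hence $\mc E$ has a carr\'e du champ, and \eqref{BE} and \eqref{revP} follow by approximation. It remains to prove strong locality. This does not follow from convexity, which also holds for some jump processes.
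\end{rem}

\section{Timelike commutators and strong locality}

We call $(\varphi,\varphi')$ a \textbf{timelike pair} if both are real with integral $1$, and $\supp\varphi$ lies in the future of $\supp\varphi'$. Fix $\beta\geq0$ in $C_c^\infty((-\frac14,\frac14))$ with integral $1$, and let $\beta_j=\beta(\cdot-j)$. By locality, for $f,g\in\mc D$,
\begin{align}
[f(\beta_3\otimes\beta_3),g(\beta_2\otimes\beta_2)]&=\big[f((\beta_3-\beta_1)\otimes\beta_3),\,g((\beta_2-\beta_4)\otimes\beta_2)\big]\label{chiralform}\\
&=\big[f(\beta_3\otimes(\beta_3-\beta_1)),\,g(\beta_2\otimes(\beta_2-\beta_4))\big].\label{antichiralform}
\end{align}

\begin{lm}\label{Tdef}
Let $f,g\in\mc D$ and $a,b\in\fk P$. The limit
\begin{align*}
\lim\frac{\im}{2\pi\eps}\,\om\big(a\,[f(\varphi),g(\varphi')]\,b\big)
\end{align*}
is finite, is the same for all timelike pairs, and depends on $a,b$ only through $ab$. Denote it by $\mc T(f,g;ab)$. Then $\mc T(f,g;z)=\mc T(g,f;z)$.
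\end{lm}

\begin{proof}
In any commutator $[f(\varphi),g(\varphi')]$ we can subtract from $\varphi$, and then from $\varphi'$, a test function with distant spacelike support, so that both have mean zero. By Lemma \ref{small} and the Cauchy--Schwarz inequality, $\om(a[f(\varphi),g(\varphi')]b)$ is $O(\eps)$. It is $o(\eps)$ if both marginals of $\varphi$, or both marginals of $\varphi'$, vanish.

Let $(\varphi,\varphi')$ and $(\varphi_1,\varphi')$ be timelike pairs, and let $\varphi_\pm$ be the marginals of $\varphi-\varphi_1$. Take $\chi$ of integral $1$ supported far to the left. Then $\varphi_+\otimes\chi+\chi\otimes\varphi_-$ is supported spacelike to $\varphi'$ and has the same marginals as $\varphi-\varphi_1$. So the two pairs give the same limit. The same argument applies to $\varphi'$. Hence all pairs give the same limit. Choosing a pair spacelike to $a$ and $b$, we see that only $ab$ matters.

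Finally, on the right side of \eqref{chiralform}, interchange the second tensor factors $\beta_3$ and $\beta_2$. This changes both test functions by functions with vanishing marginals, so it does not affect the limit. Now expand the commutator. One term vanishes by locality. In the other three, $g$ is in the future of $f$, and their signs are $-,-,+$. Their total contribution is $\mc T(g,f;z)$.
\end{proof}

\begin{lm}\label{leib}
Let $f,g_1,\dots,g_r\in\mc D$, and let $\varphi'$ be real with integral $1$. Then
\begin{align*}
\mc E(f,g_1\cdots g_r)=\sum_{i=1}^r\mc T\Big(f,g_i;\prod_{j\neq i}g_j(\varphi')\Big).
\end{align*}
\end{lm}

\begin{proof}
Choose $\varphi$ far in the future of $\varphi'$, so that $(\varphi,\varphi')$ is a timelike pair. Let $a=f(\varphi)$ and $z=g_1(\varphi')\cdots g_r(\varphi')$. By Lemma \ref{timelike}, $a'=e^{-2\pi\im\ovl L_0}ae^{2\pi\im\ovl L_0}$ commutes with $z$. By Lemma \ref{point}, up to an exponentially small error,
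\begin{align*}
(a-a')\Om=\wht\varphi\cdot(1-e^{-\pi\im H})\psi.
\end{align*}
So $\eps^{-1}(a-a')\Om$ represents $\pi\im Lf$. Therefore
\begin{align*}
\lim\eps^{-1}\om([a,z])=\lim\eps^{-1}\om([a-a',z])=-2\pi\im\int[z]\,Lf\,dm.
\end{align*}
Now expand $[a,z]$ by the Leibniz rule and use Lemma \ref{Tdef}.
\end{proof}

A priori, the commutators might concentrate on a part of $X$ of measure zero, as gradients do on the thin neck of a dumbbell. The next lemma excludes this.

\begin{lm}\label{UI}
For $f,g\in\mc D$ there is a constant $C$ such that for all $z\in\fk P_0$ and all small $\eta>0$,
\begin{align*}
|\mc T(f,g;z)|\leq C\big(\sqrt\eta\,\|z\|+\eta^{-1}\|[z]\|_2\big).
\end{align*}
\end{lm}

\begin{proof}
By translation invariance we may assume that $z$ is spacelike to $[-1,5]^2$. Let $\eta$ be less than half the parameters $T$ of $f$ and $g$. For $0\leq u\leq\eta$ set
\begin{align*}
Z_u=[f(\beta_3^u\otimes\beta_3),g(\beta_2^u\otimes\beta_2)].
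\end{align*}
Formulas \eqref{chiralform} and \eqref{antichiralform} hold for $Z_u$, with the first tensor factors rescaled. We use the second formula to compare $Z_u$ with $Z_0$, and the first to bound the average of $Z_u$.

Step 1. In $L^2(\nu_h)$, the square norms of $\wht{\beta_j^u}$, of $\wht{\beta_j^u}-\wht{\beta_j}$ and of $\wht{\beta_i}-\wht{\beta_j}$ are at most
\begin{align*}
Ce^{2hu/\eps},\qquad Ch(1+u/\eps)e^{2hu/\eps},\qquad Ch
\end{align*}
respectively. Write $Z_u$ as in \eqref{antichiralform}. By Lemma \ref{point}, each of the two entries of this commutator sends $\Om$ to a vector of norm $O(\sqrt\eps)$. This vector differs from its value at $u=0$ by $O(\sqrt{\eps(\eta+\eps)})$. Both entries are self-adjoint and commute with $z$. Hence, uniformly in $u$,
\begin{align}
|\om(z(Z_u-Z_0))|\leq C\|z\|\,\eps\sqrt{\eta+\eps}.\label{move}
\end{align}

Step 2. Write $Z_u=[A_u,B_u]$ as in \eqref{chiralform}. Then $A_u=\int F^u(s)\tau_{(s,0)}(Y')ds$. Here $F=\beta_3-\beta_1$, and $Y'$ is a bounded average of translates of $Y$ which does not depend on $u$. Let $\xi$ be $z^*\Om$. The sequence $P_+\xi$ is bounded, because $[P_+,z^*]\in\fk P_0$. So for $u\geq\eta/2$,
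\begin{align*}
A_u\xi=\wht F(e^{-u/\eps}P_+)Y'\xi+O(e^{-\eta/2\eps}).
\end{align*}
Let $u$ run through the multiples of $\eps$ in $[\eta/2,\eta]$. Since $\wht F(0)=0$, the sum $\sum_{j\in\mathbb Z}|\wht F(e^{-j}p)|^2$ is bounded in $p$. Thus $\sum_u\|A_u\xi\|^2\leq C\|\xi\|^2+o(1)$. Likewise $\sum_u\|A_u\Om\|^2\leq C$, by Lemma \ref{point}, and the same two bounds hold for $B_u$. By the Cauchy--Schwarz inequality,
\begin{align*}
\sum_u|\om(zZ_u)|\leq C\|\xi\|+o(1).
\end{align*}
The sum has about $\eta/2\eps$ terms, and $\lim\|\xi\|=\|[z]\|_2$. Averaging \eqref{move} over $u$ finishes the proof.
\end{proof}

In particular, for $z\in\fk P_0$ the number $\mc T(f,g;z)$ depends only on the class of $z$.

\begin{proof}[Proof of Main Thm. \ref{main1}]
By Rem. \ref{BErem} we only need to prove \eqref{local} for functions in $\mc D$. Lemma \ref{leib} with $r=2$, the symmetry of $\mc T$, and \eqref{carre} give
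\begin{align}
\mc T(f,g;w)=\Gamma[f,g;w]\qquad(f,g,w\in\mc D).\label{metric}
\end{align}
Fix $g\in\mc D$. The functions $w=P_tg^2$ belong to $\mc D$ and are represented by operators bounded uniformly in $t$. They converge to $g^2$ in the form norm as $t\to0$. By Lemma \ref{UI}, we obtain $\mc T(g,g;g^2)=\Gamma[g,g;g^2]$. Lemma \ref{leib} with $r=3$ now gives
\begin{align*}
\mc E(g,g^3)=3\Gamma[g,g;g^2]=3\mc E(g,g^3)-\tfrac32\mc E(g^2,g^2).
\end{align*}
That is, $4\mc E(g,g^3)=3\mc E(g^2,g^2)$.

Since $P_t$ is sub-Markovian, there are positive measures $\sigma_t$ on $\Rbb^2$ and $k_t$ on $\Rbb$ such that, for Lipschitz $F_1,F_2$ vanishing at $0$,
\begin{align*}
t^{-1}\bk{(1-P_t)F_1(g)|F_2(g)}=\int(F_1(a)-F_1(b))(F_2(a)-F_2(b))d\sigma_t+\int F_1F_2\,dk_t.
\end{align*}
The left side tends to $\mc E(F_1(g),F_2(g))$ as $t\to 0$. In view of the identity
\begin{align*}
4(a-b)(a^3-b^3)-3(a^2-b^2)^2=(a-b)^4,
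\end{align*}
we have shown that $\int(a-b)^4d\sigma_t+\int a^4dk_t\to0$. For the two functions in \eqref{local}, the first integrand vanishes when $|a-b|$ is small and the second when $|a|$ is small. So they are bounded by $C(a-b)^4$ and $Ca^4$. This proves \eqref{local}.
\end{proof}

\begin{rem}
Formula \eqref{metric} recovers the metric of $X$ from the causal structure. For $f,g,w\in\mc D$, any timelike pair $(\varphi,\varphi')$, and any $\varphi''$ of integral $1$,
\begin{align*}
\int w\,\Gamma(f,g)\,dm=\lim\frac\im{2\pi\eps}\,\om\big([f(\varphi),g(\varphi')]\,w(\varphi'')\big).
\end{align*}
\end{rem}

\section{Towers of light states}\label{towersec}

For a net $\mc A$, let $d_k$ be the infimum of the numbers $\lambda$ such that the spectral projection of $H|_{\Omega^\perp}$ for $[0,\lambda]$ has rank at least $k$. If the spectrum is discrete, $d_k$ is the $k$-th nonzero scaling dimension, counted with multiplicity.

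\begin{Mthm}\label{main2}
There is an absolute constant $C$, and for each $k\geq1$ a number $\delta_k>0$, such that every net with $d_1\leq\delta_k$ satisfies
\begin{align*}
d_k\leq Ck^2d_1.
\end{align*}
\end{Mthm}

When $\rho=1$, the lightest state may be concentrated where the vacuum is negligible, and then it is not seen in $L^2(X,m)$. The following lemma chooses $\rho$ so that this does not happen.

\begin{lm}\label{cheeger}
There is an absolute constant $\theta>0$ with the following property. Let $\mc A$ be a net for which $\eps=d_1$ is positive and sufficiently small. Let $Q$ be $e^{-H/\eps}$ minus the projection onto $\Omega$. Then there is a nonzero positive contraction $x\in M$ with $\bk{Q\iota(x)|\iota(x)}\geq\theta\,\omega(x)$.
\end{lm}

\begin{proof}
Choose a unit vector $\psi$ in the spectral subspace of $H$ for $[\eps,2\eps]$, so that $\|Q^{1/2}\psi\|\geq e^{-1}$. Let $\xi=e^{-K^2}\psi$. By \eqref{coef}, the vectors $\xi$, $\Delta^{1/4}\xi$ and $\Delta^{1/2}\xi$ are close to $\psi$ when $\eps$ is small. Write $\xi=\xi_1+\im\xi_2$ with $\xi_1,\xi_2$ fixed by the Tomita operator. Each $\xi_j$ has norm at most about $1$, and is a limit of vectors $y\Omega$ with $y=y^*\in M$. Passing to a positive or negative part, we find $y\geq0$ in $M$ with $\omega(y^2)\leq2$ and $\|Q^{1/2}\iota(y)\|\geq1/13$.

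Write $y=\sum_{j\in\mathbb Z}2^jx_j$, where $x_j=2^{-j}y1_{(2^{j-1},2^j]}(y)$. Let $q_j=\omega(x_j)$, so that $\sum_j4^jq_j\leq4$. Let $\theta'$ be the supremum of $\bk{Q\iota(x_j)|\iota(x_j)}/q_j$ over the nonzero $x_j$. By \eqref{cone}, \eqref{bdl} and the positivity of $Q$,
\begin{align*}
|\bk{Q\iota(x_j)|\iota(x_l)}|\leq\min\{q_j,\ q_l,\ \theta'\sqrt{q_jq_l}\}.
\end{align*}
Use the last bound when $|j-l|\leq12$, and the bound $q_{\max(j,l)}$ otherwise. This gives $13^{-2}\leq4(25\theta'+2^{-11})$. So $\theta'$ is bounded below by a positive absolute constant.
\end{proof}

\begin{proof}[Proof of Main Thm. \ref{main2}]
If $d_1=0$, then all $d_k$ vanish. So it suffices to consider a sequence of nets with $0<\eps=d_1\to0$, and to show that $\lim d_k/\eps\leq Ck^2$ with $C$ absolute. Take $x$ from Lemma \ref{cheeger}, put $\rho=\omega(x)$, and form $(X,m)$.

Step 1. The operator $y=R\alpha_{1/4\eps}(x)$ is a light positive contraction with $\om(y)=1$. Let $f=P_{1/4}[y]$. It is represented by $e^{-H/2\eps}\wht\iota(x)$. We have $0\leq f\leq1$, and $\Gamma(f)\leq2$ by \eqref{revP}. Testing $y$ against spacelike light contractions gives $\int f\,dm\leq1$.

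If $\lim\rho>0$, then $m$ is finite and the vacuum vectors represent a constant function. So $L\geq1$ on the functions of mean zero, and $f$ is at square distance at least $\theta$ from the constants. In this case let $s_0$ be a median of $f$.

If $\lim\rho=0$, then all classes are orthogonal to the vacuum vectors. So $L\geq1$ on all of $L^2(X,m)$, and $\|f\|_2^2\geq\theta$. In this case let $s_0=0$.

In both cases, one of the two functions $(f-s_0)_\pm$, call it $\phi$, satisfies
\begin{align*}
0\leq\phi\leq1,\qquad\Gamma(\phi)\leq2,\qquad\int\phi\,dm\leq2,\qquad\int\phi^2dm\geq\theta/2.
\end{align*}
Moreover, $\bk{w-P_1w|w}\geq\|w\|_2^2/4$ for every $w\in L^2$ supported in $\{\phi>0\}$. (In the first case, this set has at most half of the total measure.) With $b=\theta/8$, we have
\begin{align}
m(\phi>b)\geq\theta/4,\qquad m(\phi>b/2)\leq4/b.\label{levels}
\end{align}

Step 2. Let $(s,s+\eta)\subset(b/2,b)$ and $w=\min\{1,(\phi-s)_+/\eta\}$. By \eqref{levels}, \eqref{revP} and the chain rule,
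\begin{align*}
\frac\theta{16}\leq\bk{w-P_1w|w}=\int_0^1\mc E(P_tw,w)\,dt\leq\int_0^1\frac{dt}{\sqrt{2t}}\int\sqrt{\Gamma(w)}\,dm\leq\frac2\eta\,m(s<\phi<s+\eta).
\end{align*}
Hence
\begin{align}
m(s<\phi<s+\eta)\geq\theta\eta/32.\label{band}
\end{align}

Step 3. Divide $(b/2,b)$ into $2k+2$ open intervals of length $\eta=b/(4k+4)$. By \eqref{levels}, at least $k+1$ of these intervals $I$ satisfy $m(\phi\in I)\leq4/(b(k+1))$. For each of them let $w_I=\mathrm{dist}(\phi,\Rbb\setminus I)$. The chain rule, and \eqref{band} applied to the middle third of $I$, give
\begin{align*}
\mc E(w_I,w_I)\leq\frac8{b(k+1)},\qquad\|w_I\|_2^2\geq\Big(\frac\eta3\Big)^2\frac{\theta\eta}{96}.
\end{align*}
So $\mc E(w_I,w_I)\leq C'k^2\|w_I\|_2^2$ with $C'$ absolute. By the chain rule, the $w_I$ are orthogonal both in $L^2$ and for $\mc E$. Thus the spectral projection of $L$ for $[0,C'k^2]$ has rank at least $k+1$. Its range is fixed by the spectral projections of $H$ for $[0,(C'k^2+1)\eps]$. These projections therefore have rank at least $k+1$ along the ultrafilter, and $\lim d_k/\eps\leq C'k^2+1$.
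\end{proof}

\section{An example}

Let $\mc B$ be a completely rational conformal net on the circle. Let $\mc H_i$ be its irreducible modules, $h_i$ their lowest weights, and $n_i$ the dimensions of their lowest weight spaces. The Longo--Rehren Q-system defines a local extension of $\mc B\otimes\mc B$, which is a net on Minkowski space acting on $\bigoplus_i\mc H_i\otimes\mc H_{\ovl i}$ \cite{LR95,Reh00}. Below $1$, the spectrum of its conformal Hamiltonian consists of the numbers $2h_i$ with multiplicities $n_i^2$. So Main Thm. \ref{main2} yields:

\begin{co}\label{chiral}
There is an absolute constant $C$ with the following property. If the smallest nonzero weight $h_{\min}$ of a completely rational conformal net is small enough in terms of $k$, then
\begin{align*}
\sum_{0<h_i\leq Ck^2h_{\min}}n_i^2\geq k.
\end{align*}
\end{co}

Now let $\mc B$ be the net of the lattice $\sqrt{2N}\mathbb Z$. Its modules are labeled by $j\in\mathbb Z/2N$, with $h_j=j^2/4N$ and $n_j=1$ for $|j|<N$. The Longo--Rehren net thus has $d_1=1/2N$ and $d_{2j}=j^2d_1$ for $j\leq\sqrt N$. After division by $d_1$, this is the spectrum of the Laplacian on a circle. Letting $N\to\infty$ shows that the exponent $2$ in Main Thm. \ref{main2} and Cor. \ref{chiral} cannot be lowered.

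\end{document}
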